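\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\G{\Gamma}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cW{\mathcal W}

\begin{document}

\title[Residual finiteness, linearity and Adian--Rabin]
{Residual finiteness, linearity and the Adian--Rabin theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given a $\Pi^0_2$ set $S\subset\N$ and a finitely presented group $B$, we
construct a recursive sequence of finitely presented groups $G_n$ such that
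$G_n$ embeds in a right-angled Artin group if $n\in S$, and $G_n$ contains
$B$ if $n\notin S$.

It follows that residual finiteness, left-orderability and bi-orderability
are $\Pi^0_2$-complete properties of finite presentations. It also follows
that the finite presentations of linear groups cannot be enumerated, even
with an oracle for the halting problem. This answers a question of Dong and
Rauzy.
\end{abstract}

\maketitle

\section*{Introduction}

An isomorphism-invariant property $\cP$ of finitely presented groups is a
{\em Markov property} if some finitely presented group has $\cP$, and some
finitely presented group embeds in no group that has $\cP$. Adian \cite{adian}
and Rabin \cite{rabin} proved that the halting problem reduces to the problem
of recognising any such property from a finite presentation. For triviality,
freeness or hyperbolicity this determines the difficulty of the problem
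exactly, because the presentations with the property can be enumerated.
Residual finiteness and orderability are different: their definitions involve
one more quantifier. A set $S\subset\N$ is $\Pi^0_2$ if it has the form
$\{n\mid \forall i\,\exists l\ \Phi(n,i,l)\}$ with $\Phi$ decidable. A set is
{\em $\Pi^0_2$-hard} if every $\Pi^0_2$ set is many-one reducible to it, and
{\em $\Pi^0_2$-complete} if, in addition, it is $\Pi^0_2$.

Our subject is the following question: for which Markov properties is the
extra quantifier unavoidable?

If infinite recursive presentations are allowed, then every Markov property is
$\Pi^0_2$-hard \cite{BCR}. For finite presentations, the question has been
studied one property at a time. Boone and Rogers \cite{BR} showed that having
a solvable word problem is $\Sigma^0_3$-complete, and Lempp \cite{lempp} showed
that being torsion-free is $\Pi^0_2$-complete; see also \cite{chiodo}.
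Kharlampovich, Myasnikov and Sapir \cite{KMS} constructed finitely presented,
residually finite groups with arbitrarily hard word problems, and a diagonal
argument then shows that the finite presentations of residually finite groups
cannot be enumerated. That argument is unavailable for linear groups, whose
word problems are easy, and Dong and Rauzy \cite[\S1.1]{DR} recently asked
whether there is an algorithm that stops exactly on the finite presentations
of linear groups.

We shall prove a version of the Adian--Rabin theorem one level higher in the
arithmetical hierarchy. Recall that a {\em right-angled Artin group} is given
by a finite presentation in which each relation says that two of the
generators commute.

\begin{thmA}\label{t:main}
Let $S\subset\N$ be a $\Pi^0_2$ set and let $B$ be a finitely presented group.
There is a recursive sequence of finite presentations, of groups $G_n$, such
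that:
\begin{enumerate}
\item if $n\in S$, then $G_n$ embeds in a right-angled Artin group;
\item if $n\notin S$, then $B$ embeds in $G_n$.
\end{enumerate}
\end{thmA}

Right-angled Artin groups are linear over $\Z$ \cite{HsuW}, and a
$\Pi^0_2$-hard set is not recursively enumerable relative to the halting
problem. So the question of Dong and Rauzy has a negative answer.

\begin{corA}\label{c:hard}
Every Markov property that holds for all finitely presented subgroups of
right-angled Artin groups is $\Pi^0_2$-hard. In particular, no algorithm, even
with an oracle for the halting problem, stops exactly on the finite
presentations of linear groups.
\end{corA}

Here ``linear'' can mean linear over $\Z$, over $\mathbb C$, or over some
field. The corollary also applies to local indicability, the Haagerup property
and having finite cohomological dimension. For the following properties the
lower bound is exact.

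\begin{thmA}\label{t:complete}
For each of the following properties, the set of finite presentations of
groups with that property is $\Pi^0_2$-complete:
\begin{enumerate}
\item being residually finite, residually nilpotent, or residually a finite
$p$-group (for a fixed prime $p$);
\item being left-orderable, or bi-orderable;
\item having unique products, or having no zero divisors in the integral group
ring;
\item being sofic, unless every group is sofic.
\end{enumerate}
\end{thmA}

The proof of Theorem \ref{t:main} has three stages. In section
\ref{s:complexes} we encode $S$ in a sequence of finite complexes: either
$\pi_2$ vanishes, or else the fundamental group $Q$ has infinitely generated
third homology. In section \ref{s:fibre} we write down a candidate finite
presentation for a fibre product over $Q$. In the first case the presentation
is correct. In the second case the fibre product has an infinitely generated
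Schur multiplier, so the group presented maps onto a proper central extension
of it. In sections \ref{s:graph} and \ref{s:proof} we glue together copies of
this presentation, one for each triangle of a complex with fundamental group
$B$. If the presentation is correct, the resulting group embeds in a graph
product. If it is not, the elements that ought to have been trivial generate a
group containing $B$.

Several ingredients are borrowed. Section \ref{s:complexes} adapts the HNN
extensions of Aanderaa and Cohen \cite{AC}, and Lemma \ref{l:rules} is a variant
of a theorem of Kurtz and Simon \cite{KS} on Collatz functions. The candidate
presentation is that of the 1-2-3 Theorem of Baumslag, Bridson, Miller and
Short \cite{BBMS}, whose effective form is in \cite{BHMS}. Undecidable
homological alternatives were passed through the Rips construction and a fibre
product in \cite{schur} and \cite{BW}, and the link between $H_3(Q)$ and the
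Schur multiplier of a fibre product is exploited in \cite{echoes}. Lemma
\ref{l:omega} is a combinatorial form of a property of Leary's generalised
Bestvina--Brady groups \cite{leary}, and is close in spirit to Slofstra's
embedding theorem \cite{slofstra}. We prove each of these statements in the
form that we need.

Throughout, $S$ is a fixed $\Pi^0_2$ set. Homology has integer coefficients
unless others are shown.

\section{Encoding $S$ in finite complexes}\label{s:complexes}

A {\em rule} is a quadruple of integers $(a,m,b,m')$ with $m,m'\ge1$. A set of
rules determines an equivalence relation on $\Z$, namely the smallest one such
that $a+mi\sim b+m'i$ for every rule and every $i\in\Z$.

\begin{lemma}\label{l:rules}
There is an algorithm that, given $n$, outputs an integer $k\ge 1$ and a finite
set of rules such that:
\begin{enumerate}
\item if $n\in S$, every integer is equivalent to one of $0,\dots,k-1$;
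\item if $n\notin S$, there are infinitely many equivalence classes.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em counter machine} has finitely many counters, each holding a natural
number, and states $0,\dots,k-1$. It halts in state $0$. Every other state $j$
carries one instruction: either ``add $1$ to a given counter and go to $j'$'',
or ``if a given counter is positive, subtract $1$ from it and go to $j'$;
otherwise go to $j''$''. A {\em configuration} is a state together with values
for the counters. Counter machines compute all partial recursive functions
\cite{minsky}, so from $n$ we can construct a machine $\mathsf M$ that halts on
every input if and only if $n\in S$.

We give $\mathsf M$ four new counters, called {\em input, bound, clock} and
{\em scratch}, and form a machine $\mathsf M'$ with the following program.
\begin{enumerate}
\item[(a)] Empty the clock, the scratch counter and the counters of
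$\mathsf M$.
\item[(b)] Add $1$ to the bound. Using the scratch counter, copy the bound to
the clock and copy the input to the first counter of $\mathsf M$.
\item[(c)] Run $\mathsf M$ from its initial state, halting if it halts. Before
each step, return to (a) if the clock is empty, and otherwise subtract $1$ from
the clock.
\end{enumerate}
Each loop within (a), (b) or (c) decreases a counter that it never increases.
So, from any configuration, $\mathsf M'$ either halts or reaches the start of
(a). From then on it runs $\mathsf M$ on a fixed input for longer and longer
times. Thus $\mathsf M'$ halts from every configuration if and only if
$n\in S$.

Let $k$ be the number of states of $\mathsf M'$, and assign distinct primes to
its counters. If $c\neq0$ and $0\le j<k$, we let the integer $kc+j$ encode the
configuration with state $j$ in which the counter with prime $p$ holds the
$p$-adic valuation of $c$. If state $j$ adds to the counter with prime $p$, we
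take the rule $(j,k,j',kp)$. If it tests that counter, we take the rules
$$
(j,\,kp,\,j',\,k)\quad\text{and}\quad (j+kr,\,kp,\,j''+kr,\,kp)\quad(0<r<p).
$$
Each pair $(a+mi,\,b+m'i)$ arising from these rules either lies in
$\{0,\dots,k-1\}^2$ or encodes a configuration and its successor, and every
code with $j\ne0$ is the first entry of such a pair. Finally, we take the rule
$(0,k,k,k)$, which makes all multiples of $k$ equivalent. Assertion (1) follows.

If $n\notin S$, the codes of the configurations from which $\mathsf M'$ never
halts form a non-empty union of equivalence classes, containing no multiple of
$k$. The part of $c$ that is coprime to the chosen primes is constant on each
of these classes. It can be changed at will without changing the configuration
encoded, so there are infinitely many classes.
\end{proof}

\begin{prop}\label{p:complexes}
There is a recursive sequence of finite connected simplicial complexes $Y_n$
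such that:
\begin{enumerate}
\item if $n\in S$, then $\pi_2Y_n=0$;
\item if $n\notin S$, then $H_3(\pi_1Y_n;\Q)$ is infinite dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda=F(t,x)\times F(y,z)$, a product of two free groups of rank two.
Put $t_i=x^itx^{-i}$, $\xi=xy$ and $\eta=xz$. Let $D$ be the kernel of the map
$\delta:\Lambda\to\Z$ with $\delta(t)=0$, $\delta(x)=1$ and
$\delta(y)=\delta(z)=-1$. Then $D=U\rtimes F(\xi,\eta)$, where $U$ is free on
the $t_i$ and both $\xi$ and $\eta$ act by $t_i\mapsto t_{i+1}$. So
$$
D=F(t,\xi)\ast_UF(t,\eta)=\<t,\xi,\eta\mid \rho_i\ (i\in\Z)\>,
$$
where $\rho_i$ is the relation $\xi^it\xi^{-i}=\eta^it\eta^{-i}$.

For $a\in\Z$ and $m\ge1$, let $\theta_{a,m}$ be the injective endomorphism of
$\Lambda$ that sends $t$ to $t_a$ and raises $x,y,z$ to the power $m$. It sends
$t_i,\xi,\eta$ to $t_{a+mi},\xi^m,\eta^m$. Let $E$ be the multiple HNN extension
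of $\Lambda$ that has, for each rule $(a,m,b,m')$ of Lemma \ref{l:rules}, a
stable letter $s$ with
\begin{equation}\label{e:hnn}
s\,\theta_{a,m}(g)\,s^{-1}=\theta_{b,m'}(g)
\end{equation}
for all $g\in\Lambda$. Let $H<E$ be generated by $D$ and the stable letters.
Since $\delta\circ\theta_{a,m}=m\delta$, we have
$D\cap\theta_{a,m}(\Lambda)=\theta_{a,m}(D)$. So, by Britton's lemma, $H$ is the
multiple HNN extension of $D$ defined by the relations \eqref{e:hnn} with
$g\in D$.

Let $H^*$ be the finitely presented group generated by $t,\xi,\eta$ and the
stable letters, subject to $\rho_0,\dots,\rho_{k-1}$ and, for each rule and
each $\zeta\in\{\xi,\eta\}$, the relations
$$
s\,\zeta^at\zeta^{-a}\,s^{-1}=\zeta^bt\zeta^{-b},\qquad
s\,\zeta^ms^{-1}=\zeta^{m'}.
$$
One obtains $H$ from $H^*$ by imposing the remaining $\rho_i$. In $H^*$,
conjugation by $s$ carries the two sides of $\rho_{a+mi}$ to the two sides of
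$\rho_{b+m'i}$. Hence the set of $i$ for which $\rho_i$ holds in $H^*$ is a union
of equivalence classes. If $n\in S$, it follows that $H^*\to H$ is an
isomorphism.

Suppose that $n\notin S$. The Mayer--Vietoris sequence of the amalgam $D$
identifies $H_2(D)$ with the group of sums $\sum n_i[t_i]\in H_1(U)$ such that
$\sum n_i=0$. As $\theta_{a,m}$ respects the amalgam, it acts on $H_2(D)$ by
$[t_i]\mapsto[t_{a+mi}]$. The Mayer--Vietoris sequence of $H$ contains the exact
sequence
$$
\bigoplus_{\rm rules}H_2(D)\xrightarrow{\ \theta_{a,m}-\theta_{b,m'}\ }
H_2(D)\longrightarrow H_2(H).
$$
Sending $[t_i]$ to the class of $i$ maps $H_2(D)$ to the free abelian group on
the set of equivalence classes. This map kills the image of the first arrow,
and its own image has infinite rank. So $H_2(H;\Q)$ is infinite dimensional.

Now let $n$ be arbitrary. The group $E$ has an explicit finite classifying space
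$X_E$, a graph of spaces whose vertex and edge spaces are products of two
roses. Map the presentation complex of $H^*$ to $X_E$ so as to induce
$H^*\to H<E$, and let $Y_n$ be the double mapping cylinder of two copies of this
map. All the maps involved can be chosen piecewise linear and found
effectively, so we can triangulate $Y_n$. By van Kampen's theorem,
$\pi_1Y_n=E\ast_HE$.

If $n\in S$, the presentation complex of $H^*$ is the $2$-skeleton of a
$K(H,1)$. So $Y_n$ can be completed to a $K(E\ast_HE,1)$ by adding cells of
dimension at least $4$, and $\pi_2Y_n=0$. If $n\notin S$, then (2) follows from
the exact sequence
$H_3(E\ast_HE;\Q)\to H_2(H;\Q)\to H_2(E;\Q)^2$.
\end{proof}

\section{Candidate presentations for fibre products}\label{s:fibre}

We call a group {\em compact special} if it is the fundamental group of a
compact non-positively curved cube complex that admits a combinatorial local
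isometry to the Salvetti complex of a right-angled Artin group. Such a group has
a finite classifying space and embeds in the Artin group \cite{HW}. We need two
further facts. First, there is an algorithm, due to Rips \cite{rips}, that takes
a finite presentation of a group $Q_0$ and produces a finite $C'(1/6)$
presentation of a group $\G_0$, an epimorphism $\G_0\to Q_0$, and a finite
generating set for its kernel. Secondly, by the theorems of Wise \cite{wise} and
Agol \cite{agol}, every finitely presented $C'(1/6)$ group has a compact special
subgroup of finite index.

\begin{lemma}\label{l:data}
Given $n$, one can construct a finite complex $Y$, whose $2$-skeleton is the
complex of a presentation $Q=\<X\mid R\>$, and a finite presentation
$$
\G=\<A,X\mid\ yay^{-1}=\phi_y(a),\ \ r=w_r,\ \ z=1\>,
$$
such that $\G$ is compact special and $Y$ satisfies (1) and (2) of Proposition
\ref{p:complexes}. Here $a\in A$, $y\in X^{\pm1}$, $r\in R$ and $z\in Z$, and all
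of $\phi_y(a)$, $w_r$ and $z$ are words in $A^{\pm1}$.
\end{lemma}

\begin{proof}
Apply the Rips construction to $Q_0=\pi_1Y_n$. One can enumerate the subgroups
of finite index in $\G_0$, the cube complexes in the definition above, and the
isomorphisms between two finitely presented groups. So a search will find a
compact special subgroup $\G<\G_0$ of finite index. Let $Q$ be its image in
$Q_0$, and let $Y$ be the corresponding finite cover of $Y_n$ with a maximal
tree collapsed. Then $\pi_2Y=\pi_2Y_n$, and $H_3(Q;\Q)$ maps onto $H_3(Q_0;\Q)$
by transfer.

The kernel of $\G\to Q$ has finite index in that of $\G_0\to Q_0$, and we can
compute a finite generating set $A$ for it. Lift $X$ to $\G$. Relations of the
first two kinds hold in $\G$ for suitable words $\phi_y(a)$ and $w_r$. In the
group that they define, $\<A\>$ is normal with quotient $Q$. So the kernel of the
map from this group to $\G$ lies in $\<A\>$, and since $\G$ is finitely presented
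it is the normal closure of a finite set $Z$. Thus a presentation of the
required form exists, and a search will find one.
\end{proof}

Note that these searches terminate whether or not $n\in S$.

Let $N=\<A\><\G$, so that $\G/N=Q$, and let $F$ be the free group on $X$. We
regard each $\phi_y$ as an endomorphism of the free group $F(A)$, and for a word
$f=y_1\cdots y_l$ we put $\phi_f=\phi_{y_1}\circ\dots\circ\phi_{y_l}$.

We enlarge $Z$ by one word for each $3$-cell of $Y$. From the attaching map of
the cell we read off an identity $\prod f_ir_i^{\varepsilon_i}f_i^{-1}=1$ in $F$,
with $r_i\in R$, that represents it in $\pi_2Y^{(2)}$. The word
\begin{equation}\label{e:identity}
\prod f_i\,(w_{r_i}^{-1}r_i)^{\varepsilon_i}f_i^{-1}
\end{equation}
becomes freely trivial when the letters of $A$ are deleted. It is therefore
freely equal to a product of words $fa^{\pm1}f^{-1}$, with $a\in A$ and $f$ a word
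in $X^{\pm1}$. Replace each of these by $\phi_f(a)^{\pm1}$ and add the result to
$Z$. The new words are trivial in $\G$, so we still have a presentation of $\G$.

Let $J$ be the smallest normal subgroup of $F(A)$ that is mapped into itself by
every $\phi_y$ and contains $Z$ and the words
$$
\phi_y\phi_{y^{-1}}(a)\,a^{-1},\qquad \phi_r(a)\,w_ra^{-1}w_r^{-1}
\qquad(a\in A,\ y\in X^{\pm1},\ r\in R).
$$
Put $M=F(A)/J$. The $\phi_y$ define an action of $F$ on $M$, in which each
$r\in R$ acts as conjugation by $w_r$.

For $j\ge1$ we define a finitely presented group $T_j$. Its generators are $X$
and $j$ copies $A_1,\dots,A_j$ of $A$. Writing $w_v$ for the copy in $A_v$ of a
word $w$, its relations are
\begin{equation}\label{e:T}
\begin{gathered}
{[a_u,a'_v]}=1\quad(u\ne v),\qquad z_v=1,\\
ya_vy^{-1}=\phi_y(a)_v,\qquad r=(w_r)_1\cdots(w_r)_j,
\end{gathered}
\end{equation}
for all $a,a'\in A$, $z\in Z$, $y\in X^{\pm1}$, $r\in R$ and $1\le u,v\le j$.
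Thus $T_1=\G$. In general, \eqref{e:T} is our candidate presentation for the
fibre product
$$
P_j=\{(\gamma_1,\dots,\gamma_j)\in\G^j\mid \gamma_1N=\dots=\gamma_jN\}.
$$
We write $\Delta$ for diagonal embeddings.

\begin{lemma}\label{l:T}
The identity on $A$ induces an epimorphism $M\to N$, whose kernel $K$ is central
in $M$ and $F$-invariant. The identity on $A_1\cup\dots\cup A_j$ induces a
homomorphism $M^j\to T_j$ with kernel $\Delta(K)$, and there is an exact
sequence
$$
1\to K^j/\Delta(K)\to T_j\to P_j\to 1 .
$$
\end{lemma}

\begin{proof}
By \eqref{e:T}, the kernel of the map $F(A)\to T_j$ given by $w\mapsto w_v$ has
all the properties that define $J$, so it contains $J$. Hence
$T_j=(M^j\rtimes F)/C_j$, where $F$ acts diagonally and $C_j$ is the normal
closure of the elements $\Delta(w_r)^{-1}r$. These elements centralise the
normal subgroup $M^j$. So $C_j$ centralises $M^j$ and is generated by their
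$F$-conjugates. In particular, $C_j$ is the image of $C_1$ under the diagonal
embedding $M\rtimes F\to M^j\rtimes F$.

Taking $j=1$, we see that $M$ maps onto $N$ with kernel $K=M\cap C_1$, which is
central in $M$ and $F$-invariant. For general $j$ we get
$M^j\cap C_j=\Delta(K)$.

The natural map $N^j\rtimes F\to P_j$ is onto. Its kernel projects
isomorphically to the normal closure of $R$ in $F$. The image of $C_j$ lies in
this kernel and also projects onto the normal closure of $R$, so it is the whole
kernel. This gives the exact sequence.
\end{proof}

The first part of the next proposition is essentially the 1-2-3 Theorem
\cite{BBMS}.

\begin{prop}\label{p:K}
If $n\in S$ then $K=1$. If $n\notin S$ then $K\neq[K,F]$.
\end{prop}

\begin{proof}
Let $\partial:C_1\to F$ be the restriction of the projection $M\rtimes F\to F$;
its kernel is $K$. If $c\in C_1$, then $c$ and $\partial c$ differ by an element
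of $M$, so they act in the same way on $C_1$ by conjugation. Thus $\partial$ is a
crossed module. By Whitehead's theorem \cite{whitehead},
$\pi_2(Y^{(2)},Y^{(1)})\to F$ is the free crossed module on $R$. So there is an
$F$-equivariant homomorphism $\psi:\pi_2(Y^{(2)},Y^{(1)})\to C_1$, commuting with
the maps to $F$, that sends the $2$-cell $r$ to $w_r^{-1}r$. It is onto, and hence
$K=\psi(\pi_2Y^{(2)})$. It sends the attaching map of each $3$-cell to the
corresponding element \eqref{e:identity}, which is trivial in $M\rtimes F$ by our
choice of $Z$. If $n\in S$ then $\pi_2Y=0$, so the $F$-translates of these
attaching maps generate $\pi_2Y^{(2)}$, and $K=1$.

Now suppose that $K=[K,F]$. We shall show that $H_3(Q)$ is finitely generated,
which forces $n\in S$. The kernel of $T_2\to P_2$ is $F$-equivariantly isomorphic
to $K$, so its coinvariants vanish. By the five-term exact sequence, $H_2(T_2)$
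maps onto $H_2(P_2)$. As $T_2$ is finitely presented, $H_2(P_2)$ is finitely
generated.

Realise $\G\to Q$ by a fibration $K(\G,1)\to K(Q,1)$ with fibre $K(N,1)$. The
pullback of this fibration along itself is a $K(P_2,1)$. Let $V$ be the double
mapping cylinder of the two projections $K(P_2,1)\to K(\G,1)$. This is the
fibrewise join, so the homotopy fibre of $V\to K(Q,1)$ is the join of two copies
of $K(N,1)$, which is $2$-connected. Therefore $H_3(V)$ maps onto $H_3(Q)$. The
Mayer--Vietoris sequence $H_3(\G)^2\to H_3(V)\to H_2(P_2)$ shows that $H_3(V)$ is
finitely generated.
\end{proof}

\section{Graph products and triangles}\label{s:graph}

The {\em graph product} of groups indexed by the vertices of a simple graph is
the quotient of their free product in which the groups at adjacent vertices
commute. A word is a sequence of {\em syllables}, which are non-trivial elements
of the vertex groups. It is {\em reduced} if any two syllables at the same vertex
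$v$ are separated by a syllable at a vertex that is neither equal nor adjacent to
$v$. Green's normal form theorem \cite{green} (see also \cite{HsuW}) says that
each element is represented by a reduced word, which is unique up to
interchanging consecutive syllables at adjacent vertices. In particular, a graph
product of subgroups embeds in the graph product of the ambient groups.

A syllable at $v$ in a reduced word is {\em initial} if all earlier syllables are
at vertices adjacent to $v$. {\em Terminal} syllables are defined symmetrically.
Let $\lambda_v(h)$ be the initial syllable of $h$ at $v$, or $1$ if there is none.
If $g$ lies in the vertex group at $u$, then
\begin{equation}\label{e:lambda}
\lambda_v(gh)=
\begin{cases}
g\,\lambda_v(h)&\text{if }u=v,\\
\lambda_v(h)&\text{if $u$ is adjacent to $v$.}
\end{cases}
\end{equation}

Choose a finite connected $2$-dimensional simplicial complex with fundamental
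group $B$ in which every edge lies in a triangle, and let $L$ be its barycentric
subdivision. Then $L$ is a flag complex. Its vertices are coloured by $\Z/3$,
according to the dimension of the original simplex, and adjacent vertices have
different colours. Orient each edge from colour $i$ to colour $i+1$, so that the
boundary of every triangle $\tau$ is a directed cycle. We write $\partial\tau$ for
the set of three sides of $\tau$.

Suppose that each edge $v$ of $L$ is labelled by an element $g_v$ of some group.
We call the labelling {\em flat} if the three labels around each triangle commute
and have product $1$. Fix a base vertex $o$. A flat labelling defines a
homomorphism on $B=\pi_1(L,o)$, its {\em holonomy}, which sends an edge loop
$v_1^{\varepsilon_1}\cdots v_l^{\varepsilon_l}$ to
$g_{v_1}^{\varepsilon_1}\cdots g_{v_l}^{\varepsilon_l}$.

\begin{lemma}\label{l:omega}
Let $W$ be an abelian group and let $1\ne c\in W$. There is a set $\Omega$ and,
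for each edge $v$ of $L$, a homomorphism $\alpha_v:W\to{\rm Sym}(\Omega)$, such
that:
\begin{enumerate}
\item for each triangle $\tau$, the three maps $\alpha_v$ with $v\in\partial\tau$
have commuting images, and their product is the trivial map;
\item the holonomy of the flat labelling $v\mapsto\alpha_v(c)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cW$ be the graph product of copies of $W$ over the $1$-skeleton of $L$, and
write $d_p$ for the copy of $d\in W$ at the vertex $p$. The {\em height} is the
homomorphism $\cW\to W$ given by $d_p\mapsto d$. If $1\neq h\in\cW$, the terminal
syllables of $h$ lie at pairwise adjacent vertices, which span a simplex
$\sigma(h)$ of $L$. Let $\Omega$ be the set of pairs $(h,\tilde\sigma)$, where $h$
has height $c$ (so $h\ne1$) and $\tilde\sigma$ is a lift of $\sigma(h)$ to the
universal cover of $L$.

For a simplex $\tau$, let $W_\tau<\cW$ be the direct product of the groups at its
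vertices, and let $W_\tau^0$ be the subgroup of elements of trivial height. We
define an action of $W^0_\tau$ on $\Omega$. Each coset $W_\tau h$ contains a unique
element $h_0$ with no initial syllable at a vertex of $\tau$. Put
$\mu=\sigma(h_0)$ if $h_0\ne1$, and $\mu=\tau$ if $h_0=1$. For every $h'\neq 1$ in
the coset, $\mu$ is a face of $\sigma(h')$ in the first case, and $\sigma(h')$ is a
face of $\mu$ in the second. In both cases, incidence gives a bijection between
the lifts of $\sigma(h')$ and the lifts of $\mu$. We let $W^0_\tau$ act on
$(h,\tilde\sigma)$ by multiplying $h$ on the left and keeping the corresponding
lift of $\mu$ fixed.

If $v$ is a side of a triangle $\tau$, then the action of $W_v^0$ is the
restriction of the action of $W^0_\tau$. To see this, let $\mu_v$ and $\mu_\tau$ be
the simplices attached to $W_vh$ and $W_\tau h$. If $h\notin W_\tau$, then
$\mu_\tau\subseteq\mu_v\subseteq\sigma(h')$ for all $h'\in W_vh$, so fixing the lift
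of $\mu_v$ fixes the lift of $\mu_\tau$. If $h\in W_\tau$, then all the simplices
concerned are faces of $\tau$, and incident lifts lie in the same lift of $\tau$.

For an edge $v$ directed from $p$ to $q$, let $\alpha_v(d)$ be the action of
$d_pd_q^{-1}\in W_v^0$. Assertion (1) follows by calculating in the abelian group
$W_\tau^0$. If a lift of $v$ runs from $\tilde p$ to $\tilde q$, then $\alpha_v(c)$
sends $(c_q,\tilde q)$ to $(c_p,\tilde p)$. So the holonomy of an edge loop sends
$(c_o,\tilde o)$ to $(c_o,\tilde o')$, where $\tilde o'$ is the initial point of
the lift of the loop that ends at $\tilde o$. This proves (2).
\end{proof}

Let $\Theta$ be the graph whose vertices are the {\em edges} of $L$, two of them
being adjacent if they are distinct sides of a triangle.

\begin{lemma}\label{l:one}
If $\tau$ is a triangle of $L$ and $u\notin\partial\tau$, then $u$ is adjacent in
$\Theta$ to at most one element of $\partial\tau$.
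\end{lemma}

\begin{proof}
If $u$ lies in a triangle with a side of $\tau$, then $u$ has exactly one endpoint
$p$ outside $\tau$, and $p$ is joined to both ends of that side. If this happened
for two sides, then $p$ would be joined to vertices of all three colours.
\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:proof}

Given $n$, construct the data of section \ref{s:fibre}. The group $G_n$ is
generated by a copy $A_v$ of $A$ for each edge $v$ of $L$ and a copy $X_\tau$ of $X$
for each triangle $\tau$. For each $\tau$, we impose the relations \eqref{e:T} of
$T_3$ on $X_\tau$ and the three sets $A_v$ with $v\in\partial\tau$. This is a finite
presentation, and it can be computed from $n$.

Let $\cM$, $\cN$ and $\cG$ be the graph products over $\Theta$ of copies $M_v$,
$N_v$ and $\G_v$ of $M$, $N$ and $\G$. Write
$M_\tau=\prod_{v\in\partial\tau}M_v$, and define $N_\tau$ and $\G_\tau$ similarly. Let
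$T_\tau$ and $P_\tau<\G_\tau$ be the copies of $T_3$ and $P_3$ that belong to $\tau$.
Every edge of $L$ lies in a triangle, so Lemma \ref{l:T} shows that the relations
of $\cM$ hold in $G_n$. Hence $G_n$ is the colimit of the star-shaped diagram
formed by the maps
\begin{equation}\label{e:star}
\cM\longleftarrow M_\tau\longrightarrow T_\tau .
\end{equation}

A graph product of finitely many right-angled Artin groups is again a
right-angled Artin group, so $\cG$ embeds in one. Theorem \ref{t:main} is
therefore a consequence of the following two propositions.

\begin{prop}\label{p:good}
If $n\in S$, then $G_n$ embeds in $\cG$.
\end{prop}

\begin{proof}
By Proposition \ref{p:K} and Lemma \ref{l:T}, we have $\cM=\cN$ and
$T_\tau=P_\tau$. The inclusions of these groups in $\cG$ define a homomorphism
$G_n\to\cG$, which is injective on $\cN$. For $h\in\cG$, put
$$
O(h)=\{v\mid \lambda_v(h)\notin N_v\}.
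$$

\noindent{\em Claim. Suppose that $|O(h)\cap\partial\tau|\ge2$, and let $g\in\cN$.
Then $O(gh)\subseteq\partial\tau$. If moreover $g\notin N_\tau$, then
$|O(gh)|\le1$.}

\smallskip
Write $h=\gamma h'$, where $\gamma\in\G_\tau$ and $h'$ has no initial syllable in
$\partial\tau$. Write $g=g'\nu$, where $\nu\in N_\tau$ and $g'\in\cN$ has no terminal
syllable in $\partial\tau$. At least two coordinates of $\nu\gamma$ lie outside $N$,
so $\nu\gamma$ has at least two syllables.

The concatenation of reduced words for $g'$, $\nu\gamma$ and $h'$ is reduced.
Indeed, consider two syllables at the same vertex $v$ that lie in different
blocks. If $v\notin\partial\tau$, they lie in $g'$ and $h'$, and by Lemma
\ref{l:one} a syllable of $\nu\gamma$ separates them. If $v\in\partial\tau$, then one
of them is a non-terminal syllable of $g'$ or a non-initial syllable of $h'$, and
they are separated within that block.

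Let $v\in O(gh)$. The initial syllable of $gh$ at $v$ is not in $N_v$, so it does
not belong to $g'$. If it belonged to $h'$, it would be initial in $h'$. Then $v$
would lie outside $\partial\tau$ and be adjacent to two elements of $\partial\tau$,
contrary to Lemma \ref{l:one}. So the syllable belongs to $\nu\gamma$, and
$v\in\partial\tau$. If $g\notin N_\tau$, then $g'\neq1$, and the last syllable of $g'$
is at a vertex $u\notin\partial\tau$. As $v$ must be adjacent to $u$, Lemma
\ref{l:one} leaves at most one choice for $v$. This proves the claim.

\smallskip
Write a non-trivial element of $G_n$ as $g_0p_1g_1\cdots p_lg_l$, with $g_i\in\cN$,
$p_i\in P_{\tau_i}$ and $l$ minimal. If $l=0$, its image in $\cG$ is non-trivial, so
assume that $l\ge1$. By minimality, $p_i\notin N_{\tau_i}$, and
$g_i\notin N_{\tau_i}$ whenever $\tau_i=\tau_{i+1}$. The three coordinates of $p_i$
have the same image in $Q$, so they all lie outside $N$. By \eqref{e:lambda},
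\begin{equation}\label{e:flip}
O(p_ih)\supseteq\partial\tau_i\smallsetminus O(h)\qquad\text{for all }h\in\cG.
\end{equation}

Let $h_i$ be the image in $\cG$ of $p_ig_i\cdots p_lg_l$. We show by downward
induction that $|O(h_i)\cap\partial\tau_i|\ge2$. For $i=l$ this follows from
\eqref{e:flip}, since $O(g_l)$ is empty. For $i<l$, apply the claim to $h_{i+1}$,
$\tau_{i+1}$ and $g_i$. If $\tau_i\ne\tau_{i+1}$, then $O(g_ih_{i+1})$ lies in
$\partial\tau_{i+1}$, which has at most one element in common with $\partial\tau_i$.
If $\tau_i=\tau_{i+1}$, then $|O(g_ih_{i+1})|\le1$. In both cases \eqref{e:flip}
completes the induction.

Thus $O(h_1)$ is non-empty. So $h_1\notin\cN$, and $g_0h_1\ne1$.
\end{proof}

\begin{prop}\label{p:bad}
If $n\notin S$, then $B$ embeds in $G_n$.
\end{prop}

\begin{proof}
By Proposition \ref{p:K}, there is an element $k\in K$ whose image $c$ in the
abelian group $W=K/[K,F]$ is non-trivial. Label each edge $v$ of $L$ by the image
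in $G_n$ of the copy $k_v\in M_v$ of $k$. This labelling is flat, because
$\Delta(K)$ dies in each $T_\tau$. Let $\beta:B\to G_n$ be its holonomy. We shall
prove that $\beta$ is injective.

Let $\Omega$ and the $\alpha_v$ be given by Lemma \ref{l:omega}. Denote the map
$M\to N$ by $m\mapsto\bar m$, and choose a set-theoretic section $s:N\to M$. For
$m\in M$ and $g\in N$, let $\kappa(m,g)\in W$ be the image of
$s(\bar mg)^{-1}m\,s(g)\in K$. Then
$$
\kappa(mm',g)=\kappa(m,\bar m'g)\,\kappa(m',g).
$$
If $m\in K$, then $\kappa(m,g)$ is the image of $m$ in $W$, because $K$ is central in
$M$.

For $m\in M$ and $(\omega,h)\in\Omega\times\cN$, define
$$
m_v\cdot(\omega,h)=
\bigl(\alpha_v(\kappa(m,\lambda_v(h)))\,\omega,\ \bar m_vh\bigr).
$$
By the first case of \eqref{e:lambda}, this is an action of $M_v$. By the second
case, and Lemma \ref{l:omega}(1), the actions of $M_u$ and $M_v$ commute when $u$
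and $v$ are adjacent. So we have a homomorphism from $\cM$ to
$\Sigma={\rm Sym}(\Omega\times\cN)$. The copy of $K$ in $M_v$ acts trivially on the
second coordinate, and on the first through $K\to W$ and $\alpha_v$.

Let $K_\tau$ be the kernel of $M_\tau\to\Sigma$. The action on the second coordinate
shows that $K_\tau\subseteq K^3$. On the other hand, $K_\tau$ contains $[K,F]^3$, and
it contains $\Delta(K)$ by Lemma \ref{l:omega}(1). So $K_\tau$ is central in $M_\tau$
and $F$-invariant, and its image in $T_\tau$ is normal. Let $\overline T_\tau$ be the
quotient. Since the kernel of $M_\tau\to T_\tau$ is $\Delta(K)$, the kernel of
$M_\tau\to\overline T_\tau$ is exactly $K_\tau$.

We can therefore amalgamate the groups $\overline T_\tau$ with $\Sigma$, one at a
time, along the subgroups $M_\tau/K_\tau$. The resulting group contains $\Sigma$, and
by \eqref{e:star} it receives a homomorphism from $G_n$ that extends
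$\cM\to\Sigma$. The composition of this homomorphism with $\beta$ has image in
$\Sigma$, and it acts on the coordinate $\Omega$ as the holonomy of
$v\mapsto\alpha_v(c)$. By Lemma \ref{l:omega}(2) it is injective. Hence so is
$\beta$.
\end{proof}

\section{The difficulty of recognising Markov properties}

To deduce Corollary \ref{c:hard}, apply Theorem \ref{t:main} to a group $B$ that
embeds in no finitely presented group with the given property. Then $G_n$ has the
property if and only if $n\in S$. For linearity one can take any $B$ that is not
residually finite, since finitely generated linear groups are residually finite
by Malcev's theorem.

\medskip
\noindent{\bf The Proof of Theorem \ref{t:complete}.}
Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}, so they
and their subgroups have all the properties listed. Each of the properties passes
to subgroups. Those in (1) fail for $\<a,b\mid ba^2b^{-1}=a^3\>$, and those in (2)
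and (3) fail for $\Z/2$. Direct limits of sofic groups are sofic, and every group is
a direct limit of finitely presented groups. So if some group is not sofic, then
some finitely presented group is not. Thus Corollary \ref{c:hard} shows that each
of the sets in the theorem is $\Pi^0_2$-hard.

It remains to check that they are $\Pi^0_2$. A statement of the form ``for all $i$,
if $\Phi(i)$ then $\Psi(i)$'' is $\Pi^0_2$ whenever $\Phi$ and $\Psi$ are recursively
enumerable conditions. Equality of two words in a finitely presented group $G$ is
such a condition, uniformly in the presentation, and so is equality in $\Z G$.

The group $G$ is residually finite if and only if, for every word $w$, either $w=1$
in $G$ or $w$ survives in some finite quotient. For the other properties in (1),
use finite nilpotent quotients or finite $p$-quotients; recall that finitely
generated nilpotent groups are residually finite.

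By a classical criterion (see \cite{DNR}), $G$ is left-orderable if and only if the
following holds for all words $w_1,\dots,w_l$: if, for every choice of signs, the
semigroup generated by $w_1^{\varepsilon_1},\dots,w_l^{\varepsilon_l}$ contains $1$,
then some $w_i$ equals $1$. For bi-orderability, use the semigroup generated by all
the conjugates of these elements.

The group $G$ has unique products if and only if the following holds for all
non-empty finite lists of words $(a_i)$ and $(b_j)$: if each product $a_ib_j$ equals
some $a_{i'}b_{j'}$ with $(i',j')\ne(i,j)$, then one of the lists has two entries
that are equal in $G$. The absence of zero divisors says that, for all
$\alpha,\alpha'\in\Z G$, if $\alpha\alpha'=0$ then $\alpha=0$ or $\alpha'=0$.

Finally, $G$ is sofic if and only if the following holds for every word $w$ and
every $m\ge1$ (cf.~\cite{ES}): either $w=1$ in $G$, or the generators can be sent to
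permutations of a non-empty finite set so that each relator moves at most $1/m$ of
the points and $w$ moves at least half of them. Each of these statements has the
required form.\hfill$\square$

\begin{remarks}
(1) Theorem \ref{t:main} fails for every set $S$ that is not $\Pi^0_2$, as one sees
by taking $B$ not residually finite.

(2) One cannot ask, in Theorem \ref{t:main}(1), that $G_n$ be compact special or
that it embed in a direct product of free groups. Being compact special and being
residually free are Markov properties whose finite presentations can be enumerated;
for the second, see \cite{BHMS}.

(3) For linearity, Corollary \ref{c:hard} gives only a lower bound. We have not
determined its exact position in the arithmetical hierarchy.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{AC} S.~Aanderaa and D.E.~Cohen, {\em Modular machines, the word problem for
finitely presented groups and Collins' theorem}, in Word Problems II, North-Holland,
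1980, pp.~1--16.

\bibitem{adian} S.I.~Adian, {\em Algorithmic unsolvability of problems of recognition
of certain properties of groups}, Dokl. Akad. Nauk SSSR {\bf 103} (1955), 533--535.

\bibitem{agol} I.~Agol, {\em The virtual Haken conjecture}, with an appendix by
I.~Agol, D.~Groves and J.~Manning, Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{BBMS} G.~Baumslag, M.R.~Bridson, C.F.~Miller III and H.~Short, {\em Fibre
products, non-positive curvature, and decision problems}, Comment. Math. Helv.
{\bf 75} (2000), 457--477.

\bibitem{BCR} I.~Bilanovic, J.~Chubb and S.~Roven, {\em Detecting properties from
descriptions of groups}, Arch. Math. Logic {\bf 59} (2020), 293--312.

\bibitem{BR} W.W.~Boone and H.~Rogers, Jr., {\em On a problem of J.H.C.~Whitehead and
a problem of Alonzo Church}, Math. Scand. {\bf 19} (1966), 185--192.

\bibitem{schur} M.R.~Bridson, {\em The Schur multiplier, profinite completions and
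decidability}, arXiv:0907.5010.

\bibitem{echoes} M.R.~Bridson, {\em The homology of groups, profinite completions,
and echoes of Gilbert Baumslag}, arXiv:1907.08072.

\bibitem{BHMS} M.R.~Bridson, J.~Howie, C.F.~Miller III and H.~Short, {\em On the
finite presentation of subdirect products and the nature of residually free groups},
Amer. J. Math. {\bf 135} (2013), 891--933.

\bibitem{BW} M.R.~Bridson and H.~Wilton, {\em On the difficulty of presenting finitely
presentable groups}, Groups Geom. Dyn. {\bf 5} (2011), 301--325.

\bibitem{chiodo} M.~Chiodo, {\em On torsion in finitely presented groups}, Groups
Complex. Cryptol. {\bf 6} (2014), 1--8.

\bibitem{DNR} B.~Deroin, A.~Navas and C.~Rivas, {\em Groups, orders, and dynamics},
arXiv:1408.5805.

\bibitem{DR} R.~Dong and E.~Rauzy, {\em Torsion-freeness problem for matrix groups},
arXiv:2609.15378.

\bibitem{DK} G.~Duchamp and D.~Krob, {\em The lower central series of the free
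partially commutative group}, Semigroup Forum {\bf 45} (1992), 385--394.

\bibitem{ES} G.~Elek and E.~Szab\'o, {\em Hyperlinearity, essentially free actions and
$L^2$-invariants. The sofic property}, Math. Ann. {\bf 332} (2005), 421--441.

\bibitem{green} E.R.~Green, {\em Graph products of groups}, PhD thesis, University of
Leeds, 1990.

\bibitem{HW} F.~Haglund and D.T.~Wise, {\em Special cube complexes}, Geom. Funct.
Anal. {\bf 17} (2008), 1551--1620.

\bibitem{HsuW} T.~Hsu and D.T.~Wise, {\em On linear and residual properties of graph
products}, Michigan Math. J. {\bf 46} (1999), 251--259.

\bibitem{KMS} O.~Kharlampovich, A.~Myasnikov and M.~Sapir, {\em Algorithmically
complex residually finite groups}, Bull. Math. Sci. {\bf 7} (2017), 309--352.

\bibitem{KS} S.A.~Kurtz and J.~Simon, {\em The undecidability of the generalized
Collatz problem}, in Theory and Applications of Models of Computation, Lecture Notes
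in Comput. Sci. 4484, Springer, 2007, pp.~542--553.

\bibitem{leary} I.J.~Leary, {\em Uncountably many groups of type FP}, Proc. London
Math. Soc. {\bf 117} (2018), 246--276.

\bibitem{lempp} S.~Lempp, {\em The computational complexity of torsion-freeness of
finitely presented groups}, Bull. Austral. Math. Soc. {\bf 56} (1997), 273--277.

\bibitem{minsky} M.L.~Minsky, {\em Computation: finite and infinite machines},
Prentice-Hall, 1967.

\bibitem{rabin} M.O.~Rabin, {\em Recursive unsolvability of group theoretic problems},
Ann. of Math. {\bf 67} (1958), 172--194.

\bibitem{rips} E.~Rips, {\em Subgroups of small cancellation groups}, Bull. London
Math. Soc. {\bf 14} (1982), 45--47.

\bibitem{slofstra} W.~Slofstra, {\em Tsirelson's problem and an embedding theorem for
groups arising from non-local games}, J. Amer. Math. Soc. {\bf 33} (2020), 1--56.

\bibitem{whitehead} J.H.C.~Whitehead, {\em Combinatorial homotopy. II}, Bull. Amer.
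Math. Soc. {\bf 55} (1949), 453--496.

\bibitem{wise} D.T.~Wise, {\em Cubulating small cancellation groups}, Geom. Funct.
Anal. {\bf 14} (2004), 150--214.

\end{thebibliography}

\end{document}
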